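\documentclass[a4paper,oneside]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,dsfont,enumitem}
\setlist[enumerate,1]{label=\textup{(\roman*)}}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{kor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{bsp}[thm]{Example}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\LL}{LL}
\newcommand{\I}{\mathds{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Sm}{\mathcal{S}}

\title{Strong variation of L\'evy-type processes: exact criteria and moment estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We decide, for every L\'evy process and every doubling gauge function $\phi$, whether the sample paths have finite strong $\phi$-variation. The criterion is an explicit test, and it extends to L\'evy-type processes with locally comparable symbols. We also identify the limit of the variation along fine partitions for a large class of strong Markov processes. For the critical exponent $2$, which is left open by the theorems of Bretagnolle and L\'epingle, we prove a two-sided moment estimate and a necessary and sufficient condition which holds for all L\'evy-type processes. In particular, a L\'evy process has finite strong $2$-variation if, and only if, $\re\psi(\xi)=O(|\xi|^2/\log\log|\xi|)$.
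\end{abstract}

\section{Introduction}

The strong $\phi$-variation $V_\phi(t)$ of a process $(X_t)_{t\ge0}$ is the supremum of $\sum_i\phi(|X_{t_i}-X_{t_{i-1}}|)$ over all partitions of $[0,t]$. For $\phi(r)=r^p$ we write $V_p(t)$. For L\'evy processes the following results are classical.
\begin{enumerate}
\item If $1<p<2$, then $V_p$ is finite exactly when there is no Gaussian part and the L\'evy measure satisfies $\int_{|y|\le1}|y|^p\,\nu(dy)<\infty$. This is Bretagnolle's theorem \cite{bret}, see also \cite{bg,monroe}. L\'epingle \cite{lep} extended it to semimartingales and showed that $V_p$ is always finite for $p>2$, cf.\ \cite{px}.
\item For Brownian motion the exact gauge is $\phi(r)=r^2/\log\log(1/r)$, and the variation along fine partitions tends to $2t$, see Taylor \cite{taylor}.
\item For stable processes, general gauges were treated by Fristedt and Taylor \cite{ft}.
\end{enumerate}
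For L\'evy-type processes one wants to read such properties off the symbol. K\"uhn \cite{kuehn} proved moment estimates of the form $\E^x\sup_{s\le t}|X_s-x|^\alpha\le Ct$ and used them to obtain results on the $p$-variation and the small-time growth of the paths. Further criteria for finite $p$-variation are given in \cite{man,ms}. Moment estimates of this form cannot settle the borderline cases. For $\alpha=2$ the estimate holds for Brownian motion and for a compensated Poisson process, but $V_2$ is finite only for the second one. To our knowledge, neither the exponent $p=2$ nor the case of a general gauge has been resolved, even for L\'evy processes. This paper deals with both.

Let $\phi$ be a doubling gauge and $f=\phi^{-1}$. We show that a L\'evy process with exponent $\psi$ has finite strong $\phi$-variation if, and only if, $\Lambda:=\limsup_{t\to0}\phi(|X_t|)/t$ is finite. This, in turn, is equivalent to the three conditions
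\begin{equation}\label{test}
\int_{|y|\le1}\phi(|y|)\,\nu(dy)<\infty,\qquad
\sup_{|\xi|\ge1}\phi\big(\tfrac1{|\xi|}\big)|\psi(\xi)|<\infty,\qquad
\int_0^1\exp\Big(-\frac{\lambda}{tR(f(t))}\Big)\frac{dt}t<\infty
\end{equation}
for some $\lambda>0$, where $R(r)=\sup_{|\xi|\le1/r}\re\psi(\xi)$. No symmetry, scaling or sector condition is needed. Under a mild regularity assumption on $\phi$, the variation along fine partitions tends to $\Lambda t+\sum_{s\le t}\phi(|\Delta X_s|)$. Thus Taylor's theorem has a counterpart for every L\'evy process.

For L\'evy-type processes, a locally uniform version of \eqref{test} is always sufficient. We prove its necessity if the symbols at nearby points are comparable. For $p=2$ we remove this restriction. Every L\'evy-type martingale with symbol $q$ satisfies
\begin{equation}\label{intro-bdg}
\E^xV_2(\tau)\asymp\E^x\bigg[\sup_{\pi}\sum_{I\in\pi}\sup_{\xi\ne0}\frac1{|\xi|^2}\,\Phi\Big(\int_I\re q(X_s,\xi)\,ds\Big)\bigg],\qquad\Phi(u)=u\log\log(e^e+u),
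\end{equation}
for all stopping times $\tau$. Here $\pi$ runs through the partitions of $[0,\tau]$, and the constants depend only on the dimension. By localization we get a necessary and sufficient condition for finite strong $2$-variation of an arbitrary L\'evy-type process.

The closest earlier results are the following. Qian \cite{qian} and Lewko and Lewko \cite{lewko} found the order $n\log\log n$ for the strong $2$-variation of a centred random walk with $n$ steps. Sufficient conditions for finite $\phi$-variation under exponential moment assumptions are given in \cite{bw}. Integral tests like the third one in \eqref{test} are known from laws of the iterated logarithm \cite{bdm,el,savov}, and upper functions of L\'evy-type processes are studied in \cite{upper}.

Section~\ref{s-def} collects the notation. Section~\ref{s-up} relates the variation of a strong Markov process to its upper functions. The test \eqref{test} is proved in Section~\ref{s-test}, and the estimate \eqref{intro-bdg} in Section~\ref{s-two}. Each of these three sections starts with its main result and ends with examples.

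\section{Basic definitions and notation}\label{s-def}

All filtrations are right-continuous, and all processes have c\`adl\`ag paths. We write $Y^*:=\sup_t|Y_t|$ and set $e^{-\lambda/0}:=0$ for $\lambda>0$. The constant $C$ may change from line to line. \emph{The letter $h$ always denotes an integer power of $2$.}

A \emph{L\'evy-type process} is a conservative Feller process on $\R^d$ whose generator acts on $C_c^\infty(\R^d)$ as a pseudo-differential operator with symbol
\[
q(x,\xi)=-i\,b(x)\cdot\xi+\tfrac12\xi\cdot Q(x)\xi+\int\big(1-e^{iy\cdot\xi}+iy\cdot\xi\I_{\{|y|\le1\}}\big)\,N(x,dy).
\]
The symbol is locally bounded, see \cite{ltp}. For $r>0$ and a unit vector $e$ let
\begin{gather*}
H(x,r):=\sup_{|\xi|\le1/r}|q(x,\xi)|,\qquad R_e(x,r):=\sup_{|a|\le1/r}\re q(x,ae),\qquad R(x,r):=\sup_{|e|=1}R_e(x,r),\\
G(x,r):=r^{-2}\tr Q(x)+\int\big(1\wedge|y/r|^2\big)N(x,dy),
\end{gather*}
and let $b^r(x):=b(x)+\int y(\I_{\{|y|\le r\}}-\I_{\{|y|\le1\}})N(x,dy)$. We use the standard estimates, cf.\ \cite{pruitt,rs},
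\begin{equation}\label{basic}
\tfrac12R\le G\le C_dR,\qquad\sup_{|\xi|\le1/r}|\im q(x,\xi)+b^r(x)\cdot\xi|\le G(x,r),\qquad|b^r(x)|\le C_d\,rH(x,r).
\end{equation}

An \emph{It\^o process} is a semimartingale with characteristics $b_s\,ds$, $Q_s\,ds$, $N_s(dy)\,ds$, see \cite{js}. We denote by $q_s$ the exponent with triplet $(b_s,Q_s,N_s)$. A L\'evy-type process is an It\^o process with $q_s=q(X_{s-},\cdot)$, cf.\ \cite{ltp}. For $r>0$ and stopping times $S\le S'$, an It\^o process can be decomposed as
\begin{equation}\label{dec}
X_t-X_S=\int_S^tb_s^r\,ds+rY_t+\sum_{S<s\le t}\Delta X_s\I_{\{|\Delta X_s|>r\}},\qquad S\le t\le S'.
\end{equation}
Here $Y$ is a local martingale with $|\Delta Y|\le1$ which vanishes on $[0,S]$ and is constant after $S'$. For a real-valued It\^o process and an interval $I$ we put
\[
\kappa_X(I,r):=\int_I\Big(Q_s+\int(y^2\wedge r^2)\,N_s(dy)\Big)ds,\qquad\kappa_X(r):=\kappa_X((0,\infty),r).
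\]

A \emph{gauge} is an increasing homeomorphism $\phi$ of $[0,\infty)$ such that $\phi(2r)\le D\phi(r)$ for some $D\ge2$ and all $r$. In examples we specify $\phi$ only near $0$. A gauge is \emph{regular} if $\lim_{a\downarrow1}\limsup_{r\to0}\phi(ar)/\phi(r)=1$. Convex, concave and regularly varying gauges are regular. We write $f:=\phi^{-1}$, so that $f(D^jt)\ge2^jf(t)$ for $j\ge0$. Fix an integer $m\ge2$ with $2^m>D$. Then
\begin{equation}\label{gauge}
\sum_{h\le1}h\big(1\wedge|y/f(h)|^m\big)\le C\big(\phi(|y|)\wedge1\big).
\end{equation}
Indeed, the terms with $h\le\phi(|y|)$ add up to at most $2\phi(|y|)$, and those with $D^j<h/\phi(|y|)\le D^{j+1}$ to at most $2D^{j+1}2^{-jm}\phi(|y|)$. We will also need the elementary inequality
\begin{equation}\label{split}
u^2\wedge1\le(u^2\wedge\theta^{-2})\I_{\{|u|\le1\}}+\theta^{p-2}(|u|^p\wedge1),\qquad\theta\ge1,\ p\ge2.
\end{equation}

Let $w$ be a c\`adl\`ag path in a metric space $(E,\varrho)$. For $I=[s,t]$ set $\phi_I:=\phi(\varrho(w_s,w_t))$. The \emph{strong $\phi$-variation} and the \emph{limiting $\phi$-variation} are
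\[
V_\phi(T):=\sup_\pi\sum_{I\in\pi}\phi_I,\qquad V^\circ_\phi(T):=\lim_{\eta\to0}\ \sup_{\operatorname{mesh}\pi\le\eta}\ \sum_{I\in\pi}\phi_I,
\]
where $\pi$ denotes a finite partition of $[0,T]$ into intervals. We define $V_{\phi\wedge1}$ in the same way. Since $w$ is locally bounded, $V_{\phi\wedge1}(T)$ is finite if, and only if, $V_\phi(T)$ is finite.

\section{Finite variation - upper functions}\label{s-up}

Let $X$ be a strong Markov process in a separable metric space $(E,\varrho)$. By Blumenthal's zero-one law there is a measurable function $\Lambda:E\to[0,\infty]$ such that
\[
\limsup_{t\to0}\frac{\phi(\varrho(x,X_t))}t=\Lambda(x)\qquad\Pp^x\text{-a.s.}
\]
Taylor \cite{taylor} obtained his lower bound for Brownian motion from this local law and Vitali's covering theorem. His upper bound needed separate Gaussian estimates. The next theorem shows that the local behaviour gives the upper bound as well.

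\begin{thm}\label{markov}
Let $\phi$ be a gauge, $x\in E$ and $T>0$.
\begin{enumerate}
\item We have $\Pp^x$-almost surely
\begin{equation}\label{exact}
V^\circ_\phi(T)\ge\int_0^T\Lambda(X_s)\,ds+\sum_{0<s\le T}\phi(\varrho(X_{s-},X_s)).
\end{equation}
\item Suppose that there are $k_0,\delta>0$ such that
\begin{equation}\label{unif}
\epsilon:=\sup_{z\in E}\Pp^z\big(\exists t\le\delta:\phi(\varrho(z,X_t))>k_0t\big)<1.
\end{equation}
Then $V_\phi(T)<\infty$ almost surely. If $\phi$ is regular, then equality holds in \eqref{exact}.
\end{enumerate}
\end{thm}

The idea is that an unusually large increment is visible from many earlier starting times. Given a path $w$ and $k,\delta>0$, $u\in\R$, let $n_\delta(u)$ be the largest number of non-overlapping intervals $I=[s,t]\subseteq[u,u+\delta)\cap[0,\infty)$ which satisfy
\[
\phi_I>k(t-u).
\]
By right-continuity it is enough to use rational endpoints, so $n_\delta(u)$ is jointly measurable in $u$ and $w$. Put $\ell(u):=\limsup_{t\downarrow u}\phi_{[u,t]}/(t-u)$.

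\begin{lem}\label{det}
Every c\`adl\`ag path $w$ satisfies
\begin{equation}\label{det1}
V^\circ_\phi(T)\ge\int_0^T\ell(u)\,du+\sum_{0<s\le T}\phi(\varrho(w_{s-},w_s)),
\end{equation}
and, for every partition $\pi$ of $[0,T]$,
\begin{equation}\label{det2}
\sum_{I\in\pi}\big(\phi_I\wedge(k\delta)-k|I|\big)^+\le k\int_{-\infty}^Tn_\delta(u)\,du.
\end{equation}
If the last integral is finite for some $k,\delta>0$, then $V_\phi(T)<\infty$. If in addition $\phi$ is regular, then equality holds in \eqref{det1}.
\end{lem}

\begin{proof}
Choose finitely many jump times $t_i\in(0,T]$, a number $n$ and a small $\eta>0$. Let $O:=(0,T)\setminus\bigcup_i[t_i-\eta,t_i]$. Each Lebesgue point $u\in O$ of $\ell\wedge n$ is the left endpoint of arbitrarily short intervals $I\subseteq O$ with $\phi_I\ge\int_I(\ell\wedge n-\eta)$. By Vitali's theorem, finitely many disjoint intervals of this kind, each shorter than $\eta$, cover $O$ up to measure $\eta$. Together with the intervals $[t_i-\eta,t_i]$ they belong to a partition of mesh at most $\eta$. Letting $\eta\to0$, then $n\to\infty$, and exhausting the jump times proves \eqref{det1}.

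An interval $I=[s,t]$ is admissible in the definition of $n_\delta(u)$ exactly if $t-\min\{\delta,\phi_I/k\}<u\le s$. Integration in $u$ gives \eqref{det2}. If the right-hand side is finite, then $\sum_I\phi_I\wedge(k\delta)$ is bounded uniformly in $\pi$, and so $V_\phi(T)<\infty$.

Now assume that the integral is finite and that $\phi$ is regular. We need two observations. The first one is
\begin{equation}\label{det3}
\lim_{\delta'\to0}\int_{-\infty}^Tn_{\delta'}(u)\,du=0.
\end{equation}
Indeed, suppose that $n_{\delta'}(u)\ge1$ for all $\delta'>0$. By right-continuity the admissible intervals can be chosen with $s>u$. Then there are infinitely many disjoint ones, and $n_\delta(u)=\infty$. Hence \eqref{det3} follows by dominated convergence.

The second observation is that
\begin{equation}\label{det4}
\ell^*(u):=\limsup_{I\ni u,\,|I|\to0}\phi_I/|I|\le\ell(u)\quad\text{for almost all }u>0.
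\end{equation}
We argue as for Dini derivatives. For rational $c,\eta>0$ let $F$ be the set of all $u$ such that $\phi_{[u,t]}\le c(t-u)$ for $t\in(u,u+\eta)$. It suffices to show that $\ell^*(u_0)\le c$ at every density point $u_0>0$ of $F$. Fix $\gamma=D^{-j}$. If $I=[s,t]\ni u_0$ is short enough, then there is some $u\in F\cap[s-\gamma|I|,s)$, and so
\[
\varrho(w_s,w_t)\le f(c\gamma|I|)+f(c(1+\gamma)|I|)\le(1+2^{-j})f(c(1+\gamma)|I|).
\]
Therefore $\ell^*(u_0)\le c(1+\gamma)\limsup_{r\to0}\phi((1+2^{-j})r)/\phi(r)$. The right-hand side tends to $c$ as $j\to\infty$.

Fix $\delta'\le\delta$ and take partitions whose mesh tends to $0$. We sort their intervals into three classes.
\begin{itemize}
\item Intervals with $\phi_I>k\delta'$. For small mesh, each of them contains in $(s,t]$ one of the finitely many jumps larger than $f(k\delta')/2$, and its increment tends to the size of this jump. In the limit they contribute at most the sum in \eqref{det1}.
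\item Intervals with $2k|I|<\phi_I\le k\delta'$. By \eqref{det2} they contribute at most $2k\int_{-\infty}^Tn_{\delta'}(u)\,du$.
\item Intervals with $\phi_I\le2k|I|$. Their contribution is the integral of the step function $\sum_I\I_I\phi_I/|I|$, which is bounded by $2k$ almost everywhere. By Fatou's lemma and \eqref{det4}, its upper limit is at most $\int_0^T\ell(u)\,du$.
\end{itemize}
We conclude by letting $\delta'\to0$ and using \eqref{det3}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{markov}]
By the Markov property and Fubini's theorem, almost surely $\ell(u)=\Lambda(X_u)$ for almost all $u$. So (i) follows from \eqref{det1}.

For (ii) let $k:=Dk_0$ and fix $u>-\delta$. Define stopping times by $S_0:=u\vee0$ and
\[
S_{j+1}:=\inf\{t>S_j;\ \phi(\varrho(X_{S_j},X_t))>k_0(t-u)\}.
\]
Since $t-u\ge t-S_j$, the strong Markov property and \eqref{unif} give $\Pp^x(S_j<u+\delta)\le\epsilon^j$. Suppose that $\phi_{[s,t]}>k(t-u)$ and $S_j\le s$. One of the points $X_s$, $X_t$ has distance at least $\varrho(X_s,X_t)/2$ from $X_{S_j}$, and therefore $S_{j+1}\le t$. It follows that $n_\delta(u)\ge j$ implies $S_j<u+\delta$. Hence $\E^xn_\delta(u)\le\epsilon/(1-\epsilon)$, and Lemma~\ref{det} applies to almost every path.
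\end{proof}

\begin{kor}\label{homog}
Suppose that the law of $(\varrho(x,X_t))_{t\ge0}$ under $\Pp^x$ does not depend on $x$, so that $\Lambda$ is constant. If $\Lambda<\infty$, then $V_\phi(T)<\infty$ almost surely. If $\Lambda=\infty$, then $V_\phi(T)=\infty$ almost surely. For regular $\phi$, equality holds in \eqref{exact}.
\end{kor}

\begin{proof}
If $\Lambda<\infty$, then \eqref{unif} holds for $k_0>\Lambda$ and small $\delta$. If $\Lambda=\infty$, use \eqref{exact}.
\end{proof}

\begin{bsp}
\begin{enumerate}
\item Corollary~\ref{homog} applies to L\'evy processes in separable Banach spaces and in Lie groups with a left-invariant metric. For Brownian motion, it deduces Taylor's theorem from Khintchine's law of the iterated logarithm.
\item Let $X$ be a diffusion such that $\Pp^x(\sup_{s\le t}\varrho(x,X_s)>r)\le C\exp(-c(r^\beta/t)^{1/(\beta-1)})$ for some $\beta>1$, all $x$ and $r,t\le1$. This is the usual estimate on fractals. Let $\phi(r)=r^\beta(\log\log\frac1r)^{1-\beta}$. For large $k_0$ and small $h$ we have $\Pp^x(\sup_{s\le h}\varrho(x,X_s)>f(k_0h/2))\le C(\log\frac1h)^{-2}$. Summation over $h\le\delta$ gives \eqref{unif}. Thus $V^\circ_\phi(T)=\int_0^T\Lambda(X_s)\,ds<\infty$.
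\end{enumerate}
\end{bsp}

\section{Finite variation - necessary and sufficient conditions}\label{s-test}

From now on $E=\R^d$. For a L\'evy-type process $X$ and a gauge $\phi$, the first integral in \eqref{test} is replaced by
\[
J_t:=\int_0^t\!\!\int\big(\phi(|y|)\wedge1\big)\,N(X_s,dy)\,ds.
\]
The other two conditions, imposed uniformly on a closed set $K\subseteq\R^d$, read
\begin{gather}
\sup_{t\le1}\ \sup_{x\in K}\,tH(x,f(t))<\infty,\tag{A}\label{A}\\
\exists\lambda>0:\quad\int_0^1\exp\Big(-\frac\lambda{t\sup_{x\in K}R(x,f(t))}\Big)\frac{dt}t<\infty.\tag{B}\label{B}
\end{gather}
We call the symbol \emph{locally comparable} if every point has a bounded open neighbourhood $U$, with a constant $c\ge1$, such that
\begin{equation}\label{comp}
R(y,r)\le c+c\sup_{|e|=1}\inf_{z\in U}R_e(z,r),\qquad H(y,r)\le c+c\sup_{|\xi|\le1/r}\Big|\int q(z,\xi)\,\mu(dz)\Big|
\end{equation}
for all $y\in U$, $r\le1$ and all probability measures $\mu$ on $U$. This is trivially true for L\'evy processes; see Example~\ref{ex-comp} for other cases. We write $\tau_K:=\inf\{t\ge0;X_t\notin K\}$.

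\begin{thm}\label{main}
Let $X$ be a L\'evy-type process with symbol $q$, let $\phi$ be a gauge, $x\in\R^d$ and $T>0$.
\begin{enumerate}
\item If \eqref{A} and \eqref{B} hold on a closed set $K$, then
\[
\E^xV_{\phi\wedge1}(T\wedge\tau_K)\le C\big(T+\E^xJ_{T\wedge\tau_K}\big),
\]
where $C$ does not depend on $x$ and $T$.
\item If \eqref{A} and \eqref{B} hold on every compact set, then $\Pp^x$-almost surely
\[
V_\phi(T)<\infty\iff J_T<\infty.
\]
If, moreover, $\phi$ is regular, then $V^\circ_\phi(T)=\int_0^T\Lambda(X_s)\,ds+\sum_{s\le T}\phi(|\Delta X_s|)$ almost surely.
\item Let $q$ be locally comparable. If \eqref{A} and \eqref{B} hold for $K=\{0\}$, then they hold on every compact set. Otherwise $V_\phi(T)=\infty$ $\Pp^x$-almost surely.
\end{enumerate}
\end{thm}

The proof uses two lemmas, which will be needed again in Section~\ref{s-two}. Part (i) of the first one is an inequality of Fuk--Nagaev type, cf.\ \cite{fn}.

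\begin{lem}\label{tail}
Let $Y$ be a real-valued It\^o process which is a local martingale with $|\Delta Y|\le1$ and vanishes on $[0,S]$ for a stopping time $S$. Let $v\in[0,1]$ and $\theta\ge1$ be $\F_S$-measurable.
\begin{enumerate}
\item If $\langle Y\rangle_\infty\le v$, then for all $\lambda>0$ and $p\in\mathbb N$
\[
\Pp(Y^*>\lambda+2p+3)\le2\E e^{-\lambda/v}+\E\sum_s|\Delta Y_s|^p.
\]
\item For all $a>0$,
\[
\Pp\big(Y^*>a\ \text{ or }\ \theta\kappa_Y(1/\theta)<3(a+1)\,\big|\,\F_S\big)\ge\tfrac12e^{-(a+1)\theta}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
We condition on $\F_S$ and treat $v>0$ and $\theta$ as constants. (If $v=0$, then $Y=0$.)

(i) Let $Y'$ be obtained from $Y$ by removing the compensated jumps of modulus larger than $v$, and let $\rho$ be the time of the first such jump. The compensator of these jumps is bounded by $\langle Y\rangle_\infty/v\le1$. Hence $|Y|\le(Y')^*+2$ on $[0,\rho]$. Since $e^u-1-u\le u^2$ for $|u|\le1$, the processes $\exp(\pm Y'/v-\langle Y'\rangle/v^2)$ are supermartingales. Thus $\Pp((Y')^*>\lambda+1)\le2e^{-\lambda/v}$.

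By Doob's inequality, the conditional probability that $Y$ moves by more than $1$ after a stopping time is at most $v$. The overshoot is at most $1$. Applying this $p$ times gives
\[
\Pp\Big(\rho<\infty,\ \sup_{t\ge\rho}|Y_t-Y_\rho|>2p\Big)\le v^p\,\Pp(\rho<\infty)\le\E\sum_s|\Delta Y_s|^p.
\]

(ii) Let $\Gamma_t:=\int_0^t\big(\frac12\theta^2Q_s+\int(e^{\theta y}-1-\theta y)N_s(dy)\big)ds$. As $e^u-1-u\ge\frac13(u^2\wedge1)$, we have $\Gamma_\infty\ge\frac13\theta^2\kappa_Y(1/\theta)$. Stop $\exp(\theta Y-\Gamma)$ when $|Y|$ exceeds $a$. This gives a martingale with mean $1$ which is bounded by $e^{(a+1)\theta}$. Outside the event in the statement, its limit is at most $e^{a\theta-(a+1)\theta}\le\frac12$. The claim follows by taking expectations.
\end{proof}

\begin{lem}\label{count}
Let $X$ be an adapted process, $S\le S'$ stopping times and $r>0$. Let $Z$ be the largest number of non-overlapping intervals $[s,t]\subseteq[S,S']$ with $|X_t-X_s|>2r$. Suppose that $\Pp(\sup_{t\in[\sigma,S']}|X_t-X_\sigma|>r\mid\F_\sigma)\le\frac12$ for all stopping times $\sigma\in[S,S']$. Then
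\[
\E Z\le2\,\Pp\Big(\sup_{t\in[S,S']}|X_t-X_S|>r\Big).
\]
\end{lem}

\begin{proof}
Let $S_0:=S$ and $S_{j+1}:=\inf\{t\in(S_j,S'];|X_t-X_{S_j}|>r\}$. As in the proof of Theorem~\ref{markov}, $Z\ge j$ implies $S_j<\infty$. Moreover, $\Pp(S_j<\infty)\le2^{1-j}\Pp(S_1<\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $v_h:=h\sup_{z\in K}G(z,f(h))$. By \eqref{basic} and the monotonicity of $R(z,\cdot)$, condition \eqref{B} means that $\sum_{h\le1}e^{-\lambda/v_h}<\infty$ for some $\lambda>0$. In particular, it implies $v_h\to0$ as $h\to0$.

\medskip
(i) Let $\tau\le T\wedge\tau_K$ be a stopping time, and replace $X$ by the stopped process $X_{\cdot\wedge\tau}$. Choose a power of two $\delta\le1$ such that $(d+1)v_h\le\frac12$ for $h\le\delta$. Fix $h\le\delta$ and $u\in(-h,T)$. We apply \eqref{dec} with $r=f(h)$ on $[S,S']=[u\vee0,u+h]$.

By \eqref{A} and \eqref{basic}, the drift term has total variation at most $C_0r$. Each coordinate of $Y$ satisfies $\langle Y^i\rangle_\infty\le v_h\min\{1,T/h\}$. Let $L:=C_0+d(\lambda+2m+3)$. We use Lemma~\ref{tail}(i) for each coordinate, and we bound the probability of a jump larger than $r$ by the expected number of such jumps. This yields
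\begin{equation}\label{window}
\Pp^x\Big(\sup_{t\in[S,S']}|X_t-X_S|>Lr\Big)\le2d\,e^{-\lambda\max\{1,h/T\}/v_h}+(d+1)\,\E^x\!\!\sum_{u<s\le u+h}\!\!1\wedge|\Delta X_s/r|^m.
\end{equation}
From any stopping time in $[S,S']$, the conditional probability to move by more than $Lr$ until time $S'$ is at most $(d+1)v_h\le\frac12$, by Doob's inequality. Let $Z(u,h)$ be the largest number of non-overlapping intervals in $[S,S']$ with increments larger than $2Lr$. By Lemma~\ref{count}, $\E^xZ(u,h)$ is at most twice the right-hand side of \eqref{window}.

Choose $k$ such that $f(kt/2)\ge2Lf(t)$ for all $t$. An interval $[s,t]$ which is admissible for $n_\delta(u)$, and satisfies $h/2\le t-u<h$, is admissible for $Z(u,h)$. Hence $n_\delta(u)\le\sum_{h\le\delta}Z(u,h)\I_{\{u>-h\}}$. Using \eqref{gauge}, we obtain
\begin{equation}\label{nbound}
\E^x\int_{-\infty}^Tn_\delta(u)\,du\le C\sum_{h\le\delta}(T+h)e^{-\lambda\max\{1,h/T\}/v_h}+C\,\E^xJ_\tau\le C(T+\E^xJ_\tau).
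\end{equation}
In the last step we used \eqref{B} for $h\le T$, and $\sum_{h>T}he^{-\lambda h/T}\le CT$ for the other terms. Now (i) follows from \eqref{det2}.

\medskip
(ii) Let $\tau:=T\wedge\tau_K\wedge\inf\{t;J_t>n\}$ with $K=\{|z|\le n\}$. Since $J$ is left-continuous, $J_\tau\le n$. By \eqref{nbound}, Lemma~\ref{det} applies to almost every stopped path. On $\{J_T<\infty\}$ we have $\tau=T$ for large $n$, and so both claims hold on this event.

The process $J$ is the compensator of $\sum_{s\le t}\phi(|\Delta X_s|)\wedge1$. If $\rho_n$ is the time at which this sum exceeds $n$, then $\E^xJ_{\rho_n}\le n+1$. Hence the sum over $[0,T]$ is almost surely infinite on $\{J_T=\infty\}$. On that event both claims follow from \eqref{exact}.

\medskip
(iii) By \eqref{comp}, with Dirac measures $\mu$, we have $1+R(y,r)\asymp1+R(z,r)$ and $1+H(y,r)\asymp1+H(z,r)$ for $y,z\in U$ and $r\le1$. As $\R^d$ is connected, this holds uniformly on every compact set. Conditions \eqref{A} and \eqref{B} are not affected if we multiply $H$ and $R$ by a constant or add a constant. This proves the first assertion. For the second one, fix an arbitrary $x$ and its neighbourhood $U$.

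\emph{Case 1: \eqref{A} fails.} Let $\bar H:=\sup_{y\in U}H(y,r)$. Then $\phi(r)\bar H\to\infty$ along a sequence $r\to0$. We estimate exit times in the manner of \cite{pruitt,rs}. Let $\gamma:=1/(2c)$, and let $\tau$ be the exit time from the closed ball of radius $\gamma r$ around $x$. For $|\xi|\le1/r$, It\^o's formula gives
\[
\E^x\big(1-e^{i\xi\cdot(X_{t\wedge\tau}-x)}\big)=\E^x\int_0^{t\wedge\tau}q(X_s,\xi)e^{i\xi\cdot(X_s-x)}\,ds.
\]
Consequently, $|\E^x\int_0^{t\wedge\tau}q(X_s,\xi)\,ds|\le2+\gamma\bar H\,\E^x(t\wedge\tau)$. We apply \eqref{comp} to the normalized expected occupation measure of $X$ on $[0,t\wedge\tau)$ and get
\[
(\bar H/c-1)\,\E^x(t\wedge\tau)\le2+\gamma\bar H\,\E^x(t\wedge\tau).
\]
Thus $\E^x\tau\le8c/\bar H$ as soon as $\bar H\ge4c$. Along a subsequence, $\tau/\phi(\gamma r)\to0$ almost surely. Since $|X_\tau-x|\ge\gamma r$, we find $\Lambda(x)=\infty$. As $x$ was arbitrary, \eqref{exact} gives $V_\phi(T)=\infty$.

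\emph{Case 2: \eqref{A} holds and \eqref{B} fails.} If $\int(\phi(|y|)\wedge1)N(z,dy)=\infty$ for all $z$, then $J_T=\infty$, and $V_\phi(T)=\infty$ as in (ii). So let this integral be finite at some point $x_0$. It suffices again to show that $\Lambda(x)=\infty$. For $h\le1$ set
\[
r:=f(h),\qquad\epsilon_h:=hG(x_0,r),\qquad\beta_h:=h\int(1\wedge|y/r|^m)\,N(x_0,dy).
\]
The $\epsilon_h$ are positive and bounded, and $\sum_he^{-\lambda/\epsilon_h}=\infty$ for all $\lambda>0$. By \eqref{gauge}, $\sum_h\beta_h<\infty$.

Fix a large power of two $n$, and put $\theta:=a/\epsilon_h$ with a constant $a\ge\sup_h\epsilon_h$ to be chosen. Call $h$ \emph{good} if $\theta^{m-2}\beta_h\le\epsilon_h/2$. For all other $h$ we have $e^{-3\theta}\le C\epsilon_h^{m-1}\le C\beta_h$. Hence
\begin{equation}\label{div}
\sum_{h\text{ good}}e^{-3\theta}=\infty.
\end{equation}
For good $h$, inequality \eqref{split} gives $hG(x_0,r/\theta)\ge\theta^2\epsilon_h/2=a\theta/2$. By \eqref{basic} and \eqref{comp}, for small good $h$ there is a unit vector $e$ such that
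\[
h\inf_{z\in U}R_e(z,r/\theta)\ge c_1a\theta-C.
\]
The constants $c_1>0$ and $C$ do not depend on $a$, $n$ and $h$.

Apply \eqref{dec} to $e\cdot X$ on $[h/n,2h/n]$. On $\{\tau_U>2h/n\}$, the drift term is bounded by $Cr/n\le r$, because of \eqref{A} and since $n$ is large. On the same event
\[
\theta^2\kappa_Y(1/\theta)\ge\int_{h/n}^{2h/n}\big(\tfrac12R_e(X_s,r/\theta)-G(X_s,r)\big)\,ds\ge\frac{c_1a\theta-C}{2n}\ge9\theta,
\]
provided that $a=a(n)$ is large. By Lemma~\ref{tail}(ii), the event $E_h:=\{Y^*>2\}\cup\{\tau_U\le2h/n\}\in\F_{2h/n}$ satisfies $\Pp^x(E_h\mid\F_{h/n})\ge\frac12e^{-3\theta}$.

The time intervals for different $h$ do not overlap. By successive conditioning, the probability that none of finitely many given $E_h$ occurs is at most $\prod_h(1-\frac12e^{-3\theta})$. In view of \eqref{div}, infinitely many $E_h$ occur almost surely. Since $\tau_U>0$, we have $Y^*>2$ and $\tau_U>2h/n$ for infinitely many $h$. For such $h$, either $e\cdot X$ has a jump larger than $r$ in $(h/n,2h/n]$, or it moves there by more than $r$. In both cases $\sup_{t\le2h/n}|X_t-x|>r/2$. Thus $\Lambda(x)\ge n/(2D)$, and $n$ is arbitrarily large.
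\end{proof}

\begin{kor}\label{levy}
For a L\'evy process in $\R^d$ and a gauge $\phi$ the following are equivalent.
\begin{enumerate}
\item $\Pp(V_\phi(t)<\infty)>0$ for some $t>0$.
\item $\E V_{\phi\wedge1}(t)\le Ct$ for some $C$ and all $t\ge0$.
\item $\Lambda=\limsup_{t\to0}\phi(|X_t|)/t<\infty$ almost surely.
\item The three conditions \eqref{test} hold for some $\lambda>0$.
\end{enumerate}
If $\phi$ is regular, then $V^\circ_\phi(t)=\Lambda t+\sum_{s\le t}\phi(|\Delta X_s|)$ almost surely.
\end{kor}

\begin{proof}
Corollary~\ref{homog} gives (i)$\Leftrightarrow$(iii) and the formula. Parts (ii) and (iii) of Theorem~\ref{main} give (i)$\Rightarrow$(iv). Part (i) of that theorem, with $K=\R^d$, gives (iv)$\Rightarrow$(ii). The implication (ii)$\Rightarrow$(i) is clear.
\end{proof}

\begin{bsp}
\begin{enumerate}
\item None of the conditions \eqref{test} follows from the other two. Only the first one fails for $\phi(r)=r^\alpha$, $0<\alpha<2$, and the symmetric pure-jump process with $\nu(dy)=|y|^{-1-\alpha}(\log\frac1{|y|})^{-1}\I_{\{|y|<1/2\}}\,dy$. Only the second one fails for $\phi(r)=\sqrt r$ and $X_t=t$. Only the third one fails for $\phi(r)=r^2$ and Brownian motion.
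\item Let $X$ be a symmetric pure-jump L\'evy process with $\int_{|y|\le r}|y|^2\,\nu(dy)=(\log\log\frac1r)^{-\gamma}$ for small $r$, where $\gamma>0$. Let $\phi(r)=r^2(\log\log\frac1r)^\eta$. Then $tR(f(t))\asymp(\log\log\frac1t)^{\eta-\gamma}$. The sum $\sum_{s\le t}\phi(|\Delta X_s|)$ is finite for all $\eta<\gamma$, but $V_\phi(t)$ is finite if, and only if, $\eta\le\gamma-1$.
\end{enumerate}
\end{bsp}

\begin{bsp}\label{ex-comp}
The following symbols are locally comparable, so that Theorem~\ref{main} decides the question for every gauge.
\begin{enumerate}
\item Symbols which satisfy $1+\re q(x,\xi)\asymp1+\re q(0,\xi)$ and $|\im q(x,\xi)|\le C(1+\re q(x,\xi))$, locally uniformly in $x$. Both parts of \eqref{comp} are immediate.
\item The symbol $q(x,\xi)=\psi(\sigma(x)^T\xi)$ of an SDE driven by an arbitrary $d$-dimensional L\'evy process with triplet $(b,Q,\nu)$, if $\sigma$ is continuous and $\sigma(x)$ is invertible for all $x$.

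\emph{Indeed:} Let $g(\eta):=r^{-2}\eta\cdot Q\eta+\int(1\wedge|\eta\cdot y/r|^2)\,\nu(dy)$ and $\bar g:=\sup_{|\eta|\le1}g(\eta)$. By \eqref{basic} in dimension one, $R_e(z,r)\asymp g(\sigma(z)^Te)$. Moreover, $g(\sum_{i=1}^d a_i\eta_i)\le C\sum_{i=1}^d g(\eta_i)$ for bounded coefficients $a_i$. Let $e_1,\dots,e_d$ be the standard basis. If $U$ is small and $z_1,\dots,z_d\in U$, then the matrix with columns $\sigma(z_i)^Te_i$ has a uniformly bounded inverse. Hence $R(y,r)\le C\bar g\le C\sum_i\inf_{z\in U}R_{e_i}(z,r)$, which is the first part of \eqref{comp}.

Denote the last supremum in \eqref{comp} by $H_\mu$. Applying \eqref{basic} to the averaged triplet gives $\bar g\le CH_\mu$. Also $|q(z,\xi)+i\,\sigma(z)b^r\cdot\xi|\le C\bar g$ for $|\xi|\le1/r$. Since $\int\sigma\,d\mu$ has a uniformly bounded inverse, $|b^r|/r\le CH_\mu$. Therefore $H(y,r)\le C(|b^r|/r+\bar g)\le CH_\mu$.
\end{enumerate}
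\end{bsp}

\section{Moments of the strong 2-variation}\label{s-two}

For $p>2$, L\'epingle's inequality \cite{lep,px} compares the moments of $V_p^{1/p}$ of a martingale with those of its square function. For $p=2$ this fails. We now identify the quantity which takes the place of the square function. Let $\LL(u):=\log\log(e^e+u)$ and $\Phi(u):=u\LL(u)$. For an It\^o process with exponent $q_s$ and $j\in\{0,1\}$ define
\[
W_j(t):=\sup_\pi\sum_{I\in\pi}\ \sup_{|\xi|>j}\frac1{|\xi|^2}\,\Phi\Big(\int_I\re q_s(\xi)\,ds\Big),
\]
where $\pi$ runs through the partitions of $[0,t]$. The next theorem makes no assumption on $q_s$. In particular, it applies to every L\'evy-type process.

\begin{thm}\label{two}
Let $X$ be an It\^o process in $\R^d$.
\begin{enumerate}
\item If $X$ is a local martingale, then for all stopping times $\tau\le\infty$
\[
C^{-1}\,\E W_0(\tau)\le\E V_2(\tau)\le C\,\E W_0(\tau),
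\]
where $C$ depends only on $d$.
\item For every $T>0$ we have, almost surely, $V_2(T)<\infty\iff W_1(T)<\infty$.
\end{enumerate}
\end{thm}

We begin with some reductions for part (i). By stopping, we may take $\tau=\infty$. Note that
\[
\sup_{\xi\ne0}|\xi|^{-2}\Phi(\Psi(\xi))=\sup_{r>0}r^2\Phi\Big(\sup_{|\xi|\le1/r}\Psi(\xi)\Big),\qquad\Psi:=\int_I\re q_s\,ds.
\]
We apply \eqref{basic} to the exponent $\Psi$ and use $\Phi(2u)\le4\Phi(u)$. This shows that $W_0$, like $V_2$, is comparable to the sum of the corresponding quantities for the coordinates. So let $M$ be a real-valued It\^o local martingale with $M_0=0$, and write $\kappa=\kappa_M$. For the same reason we may replace $W_0$ by
\[
W(t):=\sup_\pi\sum_{I\in\pi}w(I),\qquad w(I):=\sup_{r>0}\kappa(I,r)\LL\big(\kappa(I,r)/r^2\big).
\]
We abbreviate $V:=V_2(\infty)$, $W:=W(\infty)$ and $\langle M\rangle:=\langle M\rangle_\infty$. Since $W\ge\sup_r\kappa(r)$ and $V\ge(M^*)^2$, both expectations are infinite unless $M$ is bounded in $L^2$. We assume this from now on.

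A \emph{clock} is an increasing, adapted, left-continuous process $A$ such that $A_0=0$, $\E A_\infty<\infty$ and $\langle M\rangle_t-\langle M\rangle_s\le A_t-A_s$ for $s\le t$. Given a clock and $a\in\R$, let $T_a:=\inf\{t\ge0;A_t>a\}$ and
\[
I(a,h):=\{t>0;\ a<A_t\le a+h\}=\{t>0;\ T_a<t\le T_{a+h}\}.
\]
Each $t>0$ belongs to $I(a,h)$ for a set of $a$ of Lebesgue measure $h$. Moreover, $\kappa(I(a,h),r)\le h$ for all $r$. With $L:=16$ we define
\begin{gather*}
v(a,h):=h^{-1}\kappa(I(a,h),\sqrt h)\in[0,1],\qquad v^-(a,h):=v(a-h,h),\\
\beta(a,h):=\int_{I(a,h)}\int\Big(1\wedge\frac{y^4}{h^2}\Big)N_s(dy)\,ds,\qquad
P(a,h):=\Pp\Big(\sup_{t\in I(a,h)}|M_t-M_{T_a}|>L\sqrt h\Big).
\end{gather*}
Finally, we write $\Sm F:=\sum_h\int_\R F(a,h)\,da$, where the sum is over all integer powers of two.

The variable $v$ is the truncated variance in a window, and it is not known at the start of that window. The variable $v^-$ is $\F_{T_a}$-measurable. The point of the next lemma is that $v^-$ predicts $v$ up to an error which is summable over all scales.

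\begin{lem}\label{clock}
There are absolute constants $C,\lambda>0$ such that for every clock
\[
\Sm P\le C\,\E\big(\Sm e^{-3/v}+\langle M\rangle\big)\qquad\text{and}\qquad\E\,\Sm e^{-\lambda/v}\le C\big(\Sm P+\E\langle M\rangle\big).
\]
\end{lem}

\begin{proof}
We first show that, pathwise,
\begin{equation}\label{carleson}
\Sm\beta\le4\langle M\rangle,\qquad\Sm(v-v^-)^2\le8\langle M\rangle.
\end{equation}
The first bound follows from $\sum_hh(1\wedge y^4/h^2)\le4y^2$. For the second one, note that $v(a-h,2h)\ge\frac12(v^-+v)(a,h)$. The function $g(u):=2u-u^2$ increases on $[0,1]$, and so
\[
g(v(a-h,2h))\ge\Big(\tfrac12g(v^-)+\tfrac12g(v)+\tfrac14(v-v^-)^2\Big)(a,h).
\]
Let $\gamma(h):=\int g(v(a,h))\,da\in[0,2\langle M\rangle]$. Integration gives $\int(v-v^-)^2(a,h)\,da\le4(\gamma(2h)-\gamma(h))$, and the sum over $h$ telescopes.

Fix $(a,h)$, and apply \eqref{dec} with $r=\sqrt h$ on $[T_a,T_{a+h}]$. Since $M$ is a martingale, the drift term compensates the jumps larger than $\sqrt h$. It is therefore bounded by $h/\sqrt h=\sqrt h$. The probability of such a jump is at most $\E\beta$. Furthermore, $\langle Y\rangle_\infty\le v$ and $\E\sum|\Delta Y|^4\le\E\beta$.

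Let $S:=\inf\{t\ge T_a;\langle Y\rangle_t>v^-\}$, $Y':=Y_{\cdot\wedge S}$ and $Y'':=Y-Y'$. As $\langle Y\rangle$ is continuous, $\langle Y'\rangle_\infty\le v^-$ and $\langle Y''\rangle_\infty\le|v-v^-|$. Lemma~\ref{tail}(i), with $\lambda=3$ and $p=4$, gives
\[
\Pp((Y')^*>14)\le2\E e^{-3/v^-}+\E\beta.
\]
The martingale $[Y'']-\langle Y''\rangle$ has second moment $\E\sum|\Delta Y''|^4$. By the Burkholder--Davis--Gundy inequality,
\[
\Pp((Y'')^*>1)\le C\,\E[Y'']_\infty^2\le C\,\E\big((v-v^-)^2+\beta\big).
\]
Altogether,
\begin{equation}\label{up}
P\le2\E e^{-3/v^-}+C\,\E\big((v-v^-)^2+\beta\big).
\end{equation}

For the converse we use Lemma~\ref{tail}(ii) on $\{v^->0\}$, with level $17$ and $\theta:=216/v^-$. It gives
\[
\tfrac12e^{-18\theta}\le\Pp(Y^*>17\mid\F_{T_a})+\Pp\big(\kappa_Y(1/\theta)<v^-/4\,\big|\,\F_{T_a}\big).
\]
By \eqref{split}, $v\le\kappa_Y(1/\theta)+\theta^2\beta$. On the last event we therefore have $v<v^-/2$ or $\theta^2\beta>v^-/4$. In both cases $(v^-)^3\le C((v-v^-)^2+\beta)$. Moreover, $\Pp(Y^*>17)\le P+\E\beta$. We multiply the display by $(v^-)^3\in[e^{-3/v^-},1]$ and take expectations. With $\lambda:=18\cdot216+3$ this yields
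\begin{equation}\label{low}
\E e^{-\lambda/v^-}\le2P+C\,\E\big((v-v^-)^2+\beta\big).
\end{equation}
It remains to apply $\Sm$ to \eqref{up} and \eqref{low}, and to use \eqref{carleson} and the fact that $v^-(\cdot,h)$ is a translate of $v(\cdot,h)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{two}]
\emph{Step 1: $\E V\le C\,\E W$.} We may assume $\E W<\infty$. Let $A_t:=W(t)$. Since $\kappa([s,t],r)$ is continuous in $s$, $t$ and $r$, the process $A$ is adapted and left-continuous. It satisfies $w([s,t])\le A_t-A_s$. Hence $A$ is a clock, and $w(I(a,h))\le h$.

For an integer $k\ge2$, let $j_k$ be the smallest integer with $\LL(2^{j_k}/(2k))>2k$. Then $j_k\le Ce^{2k}$. From $w(I(a,h))\le h$ we get $\kappa(I(a,h),\sqrt{2^{-j_k}h})<h/(2k)$. Consequently,
\[
\I_{\{v(a,h)>1/k\}}\le\frac{2k}h\Big(\kappa(I(a,h),\sqrt h)-\kappa\big(I(a,h),\sqrt{2^{-j_k}h}\big)\Big).
\]
Integration in $a$ and telescoping in $h$ give
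\[
\Sm\I_{\{v>1/k\}}\le2k\sum_h\Big(\kappa(\sqrt h)-\kappa\big(\sqrt{2^{-j_k}h}\big)\Big)\le2kj_k\langle M\rangle.
\]
Since $e^{-3/v}\le\sum_{k\ge2}e^{-3(k-1)}\I_{\{v>1/k\}}$, we find $\Sm e^{-3/v}\le C\langle M\rangle$. By Lemma~\ref{clock}, $\Sm P\le C\,\E\langle M\rangle$.

Let $Z(a,h)$ be the largest number of non-overlapping intervals in $[T_a,T_{a+h}]$ with increments larger than $2L\sqrt h$. By Doob's inequality and Lemma~\ref{count}, $\E Z\le2P$. Consider an interval $[s,t]$ of a partition with $M_t\neq M_s$, and choose $h$ such that $4L^2h<(M_t-M_s)^2\le8L^2h$. If $A_t-A_s\ge h/2$, then $(M_t-M_s)^2\le16L^2(A_t-A_s)$. Otherwise $[s,t]$ is admissible for $Z(a,h)$ for all $a\in[A_t-h,A_s)$, and this set has measure at least $h/2$. Therefore
\[
V\le16L^2(A_\infty+\Sm Z),\qquad\E V\le16L^2(\E W+2\,\Sm P)\le C\,\E W.
\]

\medskip
\emph{Step 2: A clock for the converse.} Assume $\E V<\infty$, and denote by $V[s,t]$ the strong $2$-variation on $[s,t]$. It is superadditive, and its square root is subadditive. We have $V[t,t+\eta]\to0$ as $\eta\to0$. Otherwise right-continuity would give infinitely many disjoint intervals whose variation is bounded below. In the same way $V[t-\eta,t]\to0$ if $M$ is continuous at $t$. So $V_2(\cdot)$ is right-continuous and jumps only when $M$ does. The jump times of an It\^o process are totally inaccessible. Hence the compensator $\tilde V$ of $V_2(\cdot)$ is continuous.

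We use the continuous clock $A_t:=\langle M\rangle_t+\tilde V_t$. It satisfies $\E A_\infty\le2\E V$ and
\begin{equation}\label{bmo}
\E\big(V[T_a,T_{a+h}]\,\big|\,\F_{T_a}\big)\le\E\big(\tilde V_{T_{a+h}}-\tilde V_{T_a}\,\big|\,\F_{T_a}\big)\le h.
\end{equation}
We claim that $\Sm P\le\E V$. The argument is of John--Nirenberg type. Fix a power of two $h_0$ and a shift $z\in[0,h_0]$. Consider the dyadic cells $\Delta=(a,a+h]$ with $h\le h_0$ and $a\in z+h\mathbb Z$. Call $\Delta$ \emph{bad} if the event defining $P(a,h)$ occurs. In this case $V[T_a,T_{a+h}]>L^2|\Delta|$. Call $\Delta$ \emph{marked} if its left neighbour $(a-h,a]$ is bad. Let $\mathcal G_n$ be the family of marked cells which are strictly contained in exactly $n$ marked cells, and let $|\mathcal G_n|$ be their total length. The event $\{\Delta\in\mathcal G_n\}$ belongs to $\F_{T_a}$.

Each marked cell lies in a maximal bad cell or in the right neighbour of one. The maximal bad cells are disjoint. Hence $|\mathcal G_0|\le2V/L^2$.

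Now fix $\Delta=(a,a+h]$ and consider the marked cells strictly inside $\Delta$. Those whose left neighbour is not contained in $\Delta$ lie in the left half of $\Delta$. By the argument just given, the others cover a set of measure at most $2V[T_a,T_{a+h}]/L^2$. With \eqref{bmo} we obtain
\[
\E|\mathcal G_{n+1}|\le\big(\tfrac12+2L^{-2}\big)\E|\mathcal G_n|\le\tfrac34\E|\mathcal G_n|.
\]
Bad cells and marked cells have the same total length. Thus
\[
\sum_{h\le h_0}\ \sum_{a\in z+h\mathbb Z}hP(a,h)=\sum_{n\ge0}\E|\mathcal G_n|\le8L^{-2}\,\E V.
\]
Averaging over $z\in[0,h_0]$ and letting $h_0\to\infty$ proves the claim. By Lemma~\ref{clock}, the variable $\Xi:=\Sm e^{-\lambda/v}$ satisfies $\E\Xi\le C\,\E V$.

\medskip
\emph{Step 3: $\E W\le C\,\E V$.} We keep the clock of Step 2. For $I=[s,t]$ let $\alpha:=A_t-A_s$ and
\[
\Xi_I:=\sum_{h\le\alpha}\int_{A_s}^{A_t-h}e^{-\lambda/v(a,h)}\,da.
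\]
Then $\sum_{I\in\pi}\Xi_I\le\Xi$ for every partition $\pi$. So it suffices to prove the pathwise bound
\begin{equation}\label{path}
w(I)\le C\alpha+4\,\Xi_I.
\end{equation}
Fix $r>0$ with $u:=\kappa(I,r)>0$, and note that $u\le\alpha$. Let $n$ be the number of powers of two in $[r^2,u/4]$. Then $u/r^2\le2^{n+3}$, and so $\LL(u/r^2)\le C+\log^+n$.

Let $h\in[r^2,u/4]$. Remove from $I$ the initial and the final piece on which $A$ increases by $h$. The rest $I'$ satisfies $\kappa(I',\sqrt h)\ge u-2h\ge u/2$. All $a$ for which $I(a,h)$ meets $I'$ lie in $[A_s,A_t-h]$. Therefore $\int_{A_s}^{A_t-h}v(a,h)\,da\ge u/2$. As $v\le1$, the set of $a\in[A_s,A_t-h]$ with $v(a,h)\ge u/(4\alpha)$ has measure at least $u/4$. It follows that $\Xi_I\ge\frac14nu\,e^{-4\lambda\alpha/u}$. For $n\ge1$ this gives
\[
u\log n\le4\lambda\alpha+u\log(4\,\Xi_I/u)\le4\lambda\alpha+4\,\Xi_I.
\]
This proves \eqref{path}, and with it part (i).

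\medskip
\emph{Step 4: Proof of (ii).} Let $M$ be the sum of the continuous martingale part of $X$ and its compensated jumps of size at most $1$. Since $X-M$ has finite variation, $V_2(T)$ is finite for $X$ exactly if it is finite for $M$.

The real parts of the exponents of $X$ and $M$ differ by at most $2N_s(\{|y|>1\})$, which is integrable on $[0,T]$. For $|\xi|\le1$, the real part of the exponent of $M$ is at most $|\xi|^2$ times an integrable function of $s$. We have $\Phi(u+u')\le4\Phi(u)+4\Phi(u')$, and $\Phi(u)\le Cu$ on bounded sets. Hence $W_1(T)$ for $X$ is finite exactly if $W_0(T)$ for $M$ is finite.

It remains to compare $V_2(T)$ and $W_0(T)$ for $M$. Let $\tau:=T\wedge\inf\{t;W_0(t)>n\}$. By left-continuity $W_0(\tau)\le n$, so $V_2(\tau)<\infty$ almost surely by (i). Next let $\tau:=T\wedge\inf\{t;V_2(t)>n\}$. As $|\Delta M|\le1$, we have $V_2(\tau)\le(\sqrt n+1)^2$, so $W_0(\tau)<\infty$ almost surely by (i). Letting $n\to\infty$ gives the two implications.
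\end{proof}

\begin{kor}\label{levy2}
A L\'evy process with exponent $\psi$ has almost surely finite strong $2$-variation on compact intervals if, and only if,
\[
\limsup_{|\xi|\to\infty}\frac{\re\psi(\xi)\log\log|\xi|}{|\xi|^2}<\infty.
\]
\end{kor}

\begin{proof}
Since $\Phi(u)/u$ is increasing, the trivial partition is optimal, and $W_1(T)=\sup_{|\xi|>1}|\xi|^{-2}\Phi(T\re\psi(\xi))$. Frequencies with $\re\psi(\xi)\le|\xi|$ play no role in either condition. For all others $|\xi|\le\re\psi(\xi)\le C|\xi|^2$, so that $\LL(T\re\psi(\xi))\asymp\LL(|\xi|)$.
\end{proof}

\begin{bsp}
\begin{enumerate}
\item Let $X$ be a real-valued L\'evy process with $Q=0$, and let $\sigma^2(r):=\int_{|y|\le r}y^2\,\nu(dy)$. Bertoin, Doney and Maller \cite{bdm} proved that, almost surely,
\[
\limsup_{t\to0}\frac{|X_t|}{\sqrt t}=\inf\Big\{a>0;\ \int_0^1\exp\Big(-\frac{a^2}{2\sigma^2(r)}\Big)\frac{dr}r<\infty\Big\}.
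\]
Suppose that $\sigma^2(r)\log\log\frac1r\to c\in(0,\infty)$. Then $\Lambda=2c$ for $\phi(r)=r^2$, and Corollary~\ref{levy} gives
\[
V^\circ_2(t)=[X]_t+2ct.
\]
Thus the limiting strong $2$-variation of a pure-jump process can be finite and strictly larger than its quadratic variation.

\item Let $X$ be a L\'evy-type process with the stable-like symbol $q(x,\xi)=|\xi|^{\alpha(x)}$, where $0<\alpha(x)\le2$. Put $\Theta(x):=\log^+\frac1{2-\alpha(x)}\in[0,\infty]$. Then almost surely
\[
\int_0^T\Theta(X_s)\,ds<\infty\implies V_2(T)<\infty\implies\sup_{k\ge1}\,k\int_0^T\I_{\{\Theta(X_s)\ge k\}}\,ds<\infty.
\]
For the first implication, note that $\LL(\int_Iq(X_s,\xi)\,ds)\le C\LL(|\xi|)$ and $|\xi|^{\alpha(x)-2}\LL(|\xi|)\le C(1+\Theta(x))$ for $|\xi|>1$. For the second one, take $I=[0,T]$ and $|\xi|=\exp(e^k)$ in the definition of $W_1(T)$.
\end{enumerate}
\end{bsp}

Table~\ref{tab} summarizes the criteria.

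\begin{table}[ht]
\centering\small
\begin{tabular}{ll|ll}
process & gauge & $V_\phi(T)<\infty$ if, and only if, & reference\\\hline
spatially homogeneous Markov & any & $\Lambda<\infty$ & Corollary~\ref{homog}\\
L\'evy & any & \eqref{test} holds & Corollary~\ref{levy}\\
L\'evy-type, locally comparable & any & \eqref{A}, \eqref{B} hold at $0$, and $J_T<\infty$ & Theorem~\ref{main}\\
L\'evy-type, arbitrary & $r^2$ & $W_1(T)<\infty$ & Theorem~\ref{two}\\
L\'evy & $r^2$ & $\re\psi(\xi)=O(|\xi|^2/\log\log|\xi|)$ & Corollary~\ref{levy2}
\end{tabular}
\caption{Criteria for finite strong variation.}\label{tab}
\end{table}

\end{document}
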